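\documentclass[12pt, reqno]{amsart}

\usepackage[a4paper, centering, total={170mm,240mm}]{geometry}
\usepackage{amssymb}
\usepackage{palatino}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=purple, urlcolor=blue]{hyperref}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\cH{{\mathcal H}}
\def\ad{\operatorname{ad}}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{rmk}[prop]{\it Remark}

\begin{document}

\title[Trimmed means, Lipschitz constants, and fixed points in $L^1$]{{\bf\Large Trimmed means, Lipschitz constants, and fixed points in $L^1$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every affine action of a higher rank lattice, such as $\operatorname{SL}(3,\Z)$, on an $L^1$ space has a fixed point if its uniform Lipschitz constant is smaller than $2$. The constant $2$ is sharp. For every $L<2$, we also find an infinite hyperbolic group all of whose $L$-Lipschitz affine actions on $L^1$ spaces have fixed points. It follows that the Lipschitz constant $2+\varepsilon$ in Dru\c{t}u and Mackay's theorem on acylindrically hyperbolic groups cannot be lowered below $2$.
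\end{abstract}

\begingroup
\def\uppercasenonmath#1{}
\let\MakeUppercase\relax
\maketitle
\endgroup

\section{{\bf Introduction}}

By a theorem of Bader, Gelander and Monod \cite{BaGeMo}, a countable group has Kazhdan's Property (T) exactly when each of its isometric affine actions on an $L^1$ space fixes a point. This rigidity disappears if the isometries are replaced by affine maps with a common Lipschitz bound $L$, and it is natural to ask how large $L$ has to be for this to happen.

Dru\c{t}u and Mackay \cite{DruMac} proved that, for every $\varepsilon>0$, every acylindrically hyperbolic group has a $(2+\varepsilon)$-Lipschitz affine action on $\ell^1$ with unbounded orbits. Many of these groups have Property (T). Proper uniformly Lipschitz affine actions on $\ell^1$ were later obtained for all hyperbolic groups by Gartland \cite{Gar}, and for all finitely generated groups with Property A by Gartland, Vergara and Zheng \cite{GaVeZh}. The latter class contains the higher rank lattices.

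Much less is known in the opposite direction. An ultraproduct argument in \cite[\S 2]{DruMac} gives, for each countable group $G$ with Property (T), a non-explicit $\varepsilon(G)>0$ such that all $(1+\varepsilon(G))$-Lipschitz affine actions of $G$ on $L^1$ spaces have bounded orbits. The range between $1+\varepsilon(G)$ and $2$ is discussed in \cite[\S 1]{DruMac}, following a question of Vergara, and it is left open there whether the constant $2$ can be lowered. We close this gap for higher rank groups.

\begin{thm}\label{Thm_rank}
Let $G$ be a connected semisimple Lie group with finite centre, all of whose simple factors have real rank at least $2$, and let $1\leq L<2$. Then every continuous $L$-Lipschitz affine action of $G$ on an $L^1$ space has a fixed point. The same is true for every irreducible lattice in $G$.
\end{thm}

The orbits are not assumed to be bounded. For lattices, the statement fails at $L=2$; see Remark \ref{Rmk_sharp}. Thus, for $n\geq 3$, all $L$-Lipschitz affine actions of $\operatorname{SL}(n,\Z)$ on $\ell^1$ have fixed points if and only if $L<2$.

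This threshold is particular to $L^1$ spaces. On $L^p$ spaces with $1<p<\infty$, the same groups have fixed points for every value of $L$. This was conjectured in \cite{BaFuGeMo}, and proved by Oppenheim \cite{Opp} and de Laat--de la Salle \cite{LaaSal}. On closed subspaces of $L^1$, on the other hand, the lattices act properly with Lipschitz constants arbitrarily close to $1$; see \cite{GaVeZh}.

Our second result concerns hyperbolic groups.

\begin{thm}\label{Thm_hyp}
For every $1\leq L<2$, there is a non-elementary hyperbolic group all of whose $L$-Lipschitz affine actions on $L^1$ spaces have a fixed point.
\end{thm}

Hence the number $2$ in Dru\c{t}u and Mackay's theorem cannot be replaced by a smaller one, even for hyperbolic groups. Passing to a common quotient, we get a single group for which unbounded orbits appear precisely at this value.

\begin{cor}\label{Cor_acyl}
There is a finitely generated acylindrically hyperbolic group $Q$ with the following properties.
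\begin{itemize}
\item[a)] If $L<2$, every $L$-Lipschitz affine action of $Q$ on an $L^1$ space has a fixed point.
\item[b)] If $L>2$, then $Q$ has an $L$-Lipschitz affine action on $\ell^1$ with unbounded orbits.
\end{itemize}
\end{cor}

Both theorems come from one criterion, which combines two tools. The first is repeated averaging over subgroups that are almost orthogonal. This method goes back to Dymara--Januszkiewicz \cite{DymJan} and Ershov--Jaikin-Zapirain \cite{ErsJai}. It was adapted to Banach spaces in \cite{Opp2}, and to large pieces of root subgroups in \cite{Opp,LaaSal}. Linear averages are not enough in $L^1$, because they do not shrink vectors with disjoint supports. The second tool is the pointwise \emph{trimmed mean}, which discards the part of a family of vectors that is almost disjointly supported. This splitting is in the spirit of Kadec--Pe{\l}czy\'nski \cite{KadPel} and of the decomposition of the bidual used in \cite{BaGeMo}. Trimmed means do not commute with the action, but the error is essentially $L-1$ times the discarded mass. This gives a contraction when $L<2$.

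We do not know whether Theorem \ref{Thm_rank} extends to all groups with Property (T), for instance to lattices in $\operatorname{Sp}(n,1)$. We also do not determine the smallest Lipschitz constant of an action of a higher rank lattice with unbounded orbits; we only show that it is at least $2$.

In Section \ref{S_prelim}, we fix our conventions and recall how actions are induced from lattices. Section \ref{S_trim} contains two inequalities for trimmed means, from which we derive the fixed point criterion in Section \ref{S_crit}. Theorem \ref{Thm_hyp} and Corollary \ref{Cor_acyl} are proved in Section \ref{S_hyp}, and Theorem \ref{Thm_rank} in Section \ref{S_rank}.

\section{{\bf Preliminaries}}\label{S_prelim}

\subsection{Affine actions on $L^1$ spaces}
All Banach spaces are real, and all groups are locally compact and second countable. An \emph{$L^1$ space} is a space $E=L^1(\Omega,\mu)$, where $(\Omega,\mu)$ is any measure space. An action of a group $G$ on $E$ by affine maps is \emph{$L$-Lipschitz} if
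\begin{align*}
\|g\cdot x-g\cdot y\|\leq L\|x-y\|,\quad\forall g\in G,\ \forall x,y\in E.
\end{align*}
It is continuous if its orbit maps are continuous. For such an action,
\begin{align}\label{word}
\|g_1\cdots g_m\cdot x-x\|\leq L\sum_{l=1}^m\|g_l\cdot x-x\|,\quad\forall g_1,\ldots,g_m\in G,\ \forall x\in E.
\end{align}

When looking for fixed points, we may and will assume that $E$ is separable and $\mu$ is $\sigma$-finite. Indeed, the smallest closed vector sublattice of $E$ that is invariant under a given countable dense subgroup of $G$ is separable and $G$-invariant, and it is an $L^1$ space of this kind by Kakutani's representation theorem.

We will use the following fact from \cite{ChaKre}. For every bounded linear operator $S$ on $E$, there is a positive operator $|S|$ on $E$, of the same norm as $S$, such that
\begin{align}\label{modulus}
|Sx|\leq |S|\,|x|,\quad\forall x\in E.
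\end{align}

\begin{rmk}\label{Rmk_sharp}
Every countably infinite group $\Gamma$ has a $2$-Lipschitz affine action on $\ell^1$ without fixed points, as observed in \cite[\S 1]{DruMac}. Namely, $\Gamma$ acts by translations on $\{f\in\ell^1(\Gamma)\mid\sum_\gamma f(\gamma)=1\}$, isometrically and without fixed points. Restriction to $\Gamma\setminus\{e\}$ is an affine bijection from this set onto $\ell^1(\Gamma\setminus\{e\})$, and it multiplies each distance by a factor between $\frac12$ and $1$.
\end{rmk}

\subsection{Convolution operators}
We write $\|\sigma\|$ for the total variation norm of a signed measure $\sigma$ on $G$. If $\sigma$ has compact support and $\xi$ is a continuous map from $G$ to a Hilbert space $\cH$, we put
\begin{align*}
(\rho(\sigma)\xi)(k)=\int\xi(kg)\,d\sigma(g),\quad\forall k\in G.
\end{align*}
Then $\rho(\sigma\ast\sigma')=\rho(\sigma)\rho(\sigma')$. If $G$ is unimodular, the same formula defines an operator on $L^2(G;\cH)$ of norm at most $\|\sigma\|$. For $K\subset G$, we set
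\begin{align*}
[\xi]_K=\sup\left\{\|\xi(kg)-\xi(k)\|\ \mid\ k\in G,\ g\in K\right\}\in[0,\infty].
\end{align*}

\subsection{Induction from a lattice}
Let $G$ be as in Theorem \ref{Thm_rank}, and let $\Gamma$ be an irreducible lattice in $G$. The group $\Gamma$ is finitely generated; let $|\cdot|$ be a word length on it. By \cite[\S 2]{Sha}, there is a Borel set $B\subset G$ with $G=\bigsqcup_{\gamma\in\Gamma}B\gamma$ such that the element $\alpha(g,b)\in\Gamma$ determined by $gb\in B\alpha(g,b)$ satisfies
\begin{align}\label{integrable}
\int_B|\alpha(g,b)|\,db<\infty,\quad\forall g\in G.
\end{align}
The next lemma is standard; compare \cite[\S 8]{BaFuGeMo} and \cite[\S 3]{DruMac}. We recall the argument because we need the Lipschitz constant to be preserved.

\begin{lem}\label{Lem_induc}
Let $L\geq 1$. If every continuous $L$-Lipschitz affine action of $G$ on an $L^1$ space has a fixed point, then the same holds for $\Gamma$.
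\end{lem}
\begin{proof}
Consider an $L$-Lipschitz affine action of $\Gamma$ on a separable $L^1$ space $E$. The space $L^1(B;E)$ is again a separable $L^1$ space. We extend each of its elements to $G$ by the rule $f(b\gamma)=\gamma^{-1}\cdot f(b)$, and define $(g\cdot f)(b)=f(g^{-1}b)$. For $b\in B$, we have
\begin{align*}
(g\cdot f)(b)=\alpha(g^{-1},b)^{-1}\cdot f(b'),
\end{align*}
where $b\mapsto b'$ is a measure preserving bijection of $B$. By \eqref{word}, there is $c>0$ such that $\|\gamma\cdot x\|\leq L\|x\|+c|\gamma|$ for all $\gamma\in\Gamma$ and $x\in E$. Hence \eqref{integrable} shows that $g\cdot f$ belongs to $L^1(B;E)$, and we obtain an $L$-Lipschitz affine action of $G$.

The orbit maps are measurable. By separability, given $f$ and $\varepsilon>0$, there is $f_0$ such that $A=\{g\mid\|g\cdot f-f_0\|<\varepsilon\}$ has positive Haar measure. Then $A^{-1}A$ is a neighbourhood of the identity on which $\|g\cdot f-f\|\leq 2L\varepsilon$. So the action is continuous, and it has a fixed point $f$. By Fubini's theorem, $f$ is almost everywhere equal to a constant on $G$, and this constant is fixed by $\Gamma$.
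\end{proof}

\section{{\bf Trimmed means}}\label{S_trim}

No group is involved in this section. Let $E=L^1(\Omega,\mu)$, let $(K,\nu)$ be a probability space, and let $\E$ denote integration with respect to $\nu$. The symbol $\iint$ stands for the integral over $\Omega\times\R$. For $u\in L^1(K;E)=L^1(K\times\Omega)$, define
\begin{align*}
p_u(\omega,t)=\nu\{g\in K\ \mid\ u(g)(\omega)>t\},\quad\omega\in\Omega,\ t\in\R.
\end{align*}
We regard each $x\in E$ as a constant function on $K$, so that $p_x$ is the indicator function of $\{(\omega,t)\mid x(\omega)>t\}$. We have $\iint|p_x-p_y|=\|x-y\|$ for $x,y\in E$, and $p_u$ is the average of the functions $p_{u(g)}$. Therefore
\begin{align}\label{layer}
(\E u)(\omega)=\int_\R(p_u-p_0)(\omega,t)\,dt,\qquad \iint|p_u-p_v|\leq\E\|u-v\|.
\end{align}

For $\tau\in(0,\frac14]$, let $\Phi_\tau:[0,1]\to[0,1]$ be equal to $0$ on $[0,\tau]$, equal to $1$ on $[1-\tau,1]$, and affine on $[\tau,1-\tau]$. This function is $2$-Lipschitz, it satisfies $\Phi_\tau(p)\leq p$ for $p\leq\frac12$, and
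\begin{align*}
\Phi_\tau(1-p)=1-\Phi_\tau(p),\qquad|\Phi_\tau(p)-p|\leq\min\{\tau,p,1-p\},\quad\forall p\in[0,1].
\end{align*}
We define the \emph{trimmed mean} $m_\tau(u)\in E$, the \emph{discarded mass} $s_\tau(u)$, and the \emph{radius} $r(u)$ by
\begin{gather*}
m_\tau(u)(\omega)=\int_\R(\Phi_\tau(p_u)-p_0)(\omega,t)\,dt,\\
s_\tau(u)=\iint|\Phi_\tau(p_u)-p_u|,\qquad r(u)=\iint\min\{p_u,1-p_u\}.
\end{gather*}
In words, $m_\tau(u)(\omega)$ is the average of the values $u(g)(\omega)$ after removing the proportion $\tau$ of largest values and the proportion $\tau$ of smallest ones. By \eqref{layer}, the maps $m_\tau$, $s_\tau$ and $r$ are Lipschitz on $L^1(K;E)$, and
\begin{align}\label{basic}
s_\tau(u)\leq r(u)\leq\E\|u-x\|,\qquad\|m_\tau(u)-x\|\leq 2\,\E\|u-x\|,\quad\forall x\in E.
\end{align}

The first lemma measures how far trimmed means are from commuting with an affine map. The second term on its left-hand side is what allows us to reach the constant $2$.

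\begin{lem}\label{Lem_compare}
Let $T:E\to E$ be an $L$-Lipschitz affine map. For all $u\in L^1(K;E)$ and $\tau,\tau'\in(0,\frac14]$,
\begin{align*}
\|Tm_\tau(u)-m_{\tau'}(Tu)\|+s_{\tau'}(Tu)\leq L\,s_\tau(u)+5L\frac{\tau'}{\tau}\,r(u).
\end{align*}
\end{lem}
\begin{proof}
We begin by approximating $u$ by an order bounded function. Write $p=p_u$ and, for $g\in K$, define a function $\chi_g:\Omega\times\R\to[0,1]$ by
\begin{align*}
\chi_g=\begin{cases}
\dfrac{\Phi_\tau(p)}{p}\,p_{u(g)} & \text{where } p\leq\frac12,\\[3mm]
1-\dfrac{1-\Phi_\tau(p)}{1-p}\,(1-p_{u(g)}) & \text{where } p>\frac12,
\end{cases}
\end{align*}
with the convention $0/0=0$. Averaging over $g$, we get
\begin{align*}
\E\chi_g=\Phi_\tau(p),\qquad\E|\chi_g-p_{u(g)}|=|\Phi_\tau(p)-p|.
\end{align*}
Moreover, $\chi_g=\Phi_\tau(p)$ wherever $p\notin(\tau,1-\tau)$. Put
\begin{align*}
v(g)(\omega)=\int_\R(\chi_g-p_0)(\omega,t)\,dt,
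\end{align*}
and let $W(\omega)$ be the Lebesgue measure of $\{t\mid\tau<p(\omega,t)<1-\tau\}$. Then
\begin{align*}
\E v=m_\tau(u),\qquad\E\|u-v\|\leq s_\tau(u),\qquad|v(g)-\E v|\leq W,\qquad\|W\|\leq\frac{r(u)}{\tau}.
\end{align*}
Let $S$ be the linear part of $T$. We have $\E Tv=Tm_\tau(u)$, and \eqref{modulus} gives $|Tv(g)-\E Tv|\leq|S|W$ for almost every $g$. Hence the subset of $\Omega\times\R$ on which $0<p_{Tv}<1$ has measure at most $2Lr(u)/\tau$.

Next, we claim that for all $a,b\in[0,1]$,
\begin{align}\label{scalar}
|\Phi_{\tau'}(a)-b|+|\Phi_{\tau'}(a)-a|\leq(1+4\tau')|a-b|+2\tau'\,\mathbf{1}_{\{0<b<1\}}.
\end{align}
The left-hand side is always at most $|a-b|+2\tau'$. This proves \eqref{scalar} if $0<b<1$, and also if $|a-b|\geq\frac12$. In the remaining cases, either $b=0$ and $a<\frac12$, or $b=1$ and $a>\frac12$. Then $\Phi_{\tau'}(a)$ lies between $a$ and $b$, so the left-hand side equals $|a-b|$.

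We apply \eqref{scalar} with $a=p_{Tu}$ and $b=p_{Tv}$, and integrate over $\Omega\times\R$. By \eqref{layer},
\begin{align*}
\|m_{\tau'}(Tu)-Tm_\tau(u)\|+s_{\tau'}(Tu)&\leq(1+4\tau')\,\E\|Tu-Tv\|+4L\frac{\tau'}{\tau}r(u)\\
&\leq(1+4\tau')L\,s_\tau(u)+4L\frac{\tau'}{\tau}r(u).
\end{align*}
Since $4s_\tau(u)\leq r(u)/\tau$, the lemma follows.
\end{proof}

The second lemma says that trimmed means are controlled by a Hilbert space norm.

\begin{lem}\label{Lem_hilbert}
Let $u,v\in L^1(K;E)$, and let $\Delta$ be the norm of $p_u-p_v$ in $L^2(\Omega\times\R)$. For every $\tau\in(0,\frac14]$,
\begin{align*}
\|m_\tau(u)-m_\tau(v)\|\leq\frac{4}{\tau}\left(\Delta^2+\Delta\sqrt{r(u)}\right).
\end{align*}
\end{lem}
\begin{proof}
Let $A\subset\Omega\times\R$ be the set on which $\Phi_\tau(p_u)\neq\Phi_\tau(p_v)$. At each point of $A$, either $|p_u-p_v|\geq\tau/2$ or $\min\{p_u,1-p_u\}\geq\tau/2$. Hence the measure of $A$ is at most
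\begin{align*}
\frac{4\Delta^2}{\tau^2}+\frac{2r(u)}{\tau}\leq\frac{4}{\tau^2}\left(\Delta+\sqrt{r(u)}\right)^2.
\end{align*}
Since $\|m_\tau(u)-m_\tau(v)\|\leq 2\iint_A|p_u-p_v|$, we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{{\bf A fixed point criterion}}\label{S_crit}

Let $G$ be a group, $n\geq 2$ an integer, and $\eta\in(0,1]$. An \emph{$(n,\eta)$-triangle} in $G$ consists of
\begin{itemize}
\item compact symmetric sets $K_i^0\supset K_i^1\supset\cdots\supset K_i^n$ containing the identity, for $i\in\{1,2,3\}$;
\item a probability measure $\nu_i^j$ on each $K_i^j$;
\item a compactly supported probability measure $\kappa_{ia}=\kappa_{ai}$ on $G$, for each pair $i\neq a$ in $\{1,2,3\}$;
\end{itemize}
such that the following conditions hold whenever $i\neq a$ and $0\leq j<n$.
\begin{itemize}
\item[(A1)] $\|\kappa_{ia}\ast\delta_h-\kappa_{ia}\|\leq\eta$ for all $h\in K_i^0\cup K_a^0$.
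\item[(A2)] $\|\delta_h\ast\nu_i^j-\nu_i^j\|\leq\eta$ for all $h\in K_i^{j+1}$.
\item[(A3)] For all $h\in K_i^{j+1}\cup K_a^{j+1}$, and every continuous map $\xi$ from $G$ to a Hilbert space $\cH$,
\begin{align*}
\|\rho(\delta_h\ast\nu_i^j-\nu_i^j)\xi\|_{L^2(\kappa_{ia};\cH)}\leq\eta\,[\xi]_{K_i^j}+4\,[\xi]_{K_a^j}.
\end{align*}
\end{itemize}
Condition (A3) says that, if a function is almost invariant in the direction $a$, then its average in the direction $i$ is almost invariant in both directions. In Section \ref{S_hyp}, the sets $K_i^j$ will be finite subgroups that do not depend on $j$. In Section \ref{S_rank}, they will be segments of one-parameter subgroups.

Given a triangle and an action of $G$ on $E$, we write
\begin{align*}
D_i^j(y)=\sup_{g\in K_i^j}\|g\cdot y-y\|,\qquad D^j(y)=\max_i D_i^j(y),\quad\forall y\in E.
\end{align*}

\begin{prop}\label{Prop_crit}
For every $1\leq L<2$, there are $n\geq 2$, $\eta\in(0,1]$ and $C>0$ with the following property. Let $G$ be a group endowed with an $(n,\eta)$-triangle and a continuous $L$-Lipschitz affine action on a separable $L^1$ space $E$. Then, for every $x\in E$, there is $x'\in E$ such that
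\begin{align*}
D^n(x')\leq\tfrac12D^0(x),\qquad\|x'-x\|\leq C\,D^0(x).
\end{align*}
\end{prop}

We first describe the operation that will be iterated in the proof. Consider a triangle and an action as above, and fix $y\in E$, $i\in\{1,2,3\}$ and $j<n$. For $k\in G$, define a function $u_k$ on the probability space $(K_i^j,\nu_i^j)$ by $u_k(g)=kg\cdot y$. For $\tau\in(0,\frac14]$ and $a\neq i$, put
\begin{align}\label{def_wz}
w_\tau(k)=m_\tau(u_k),\qquad z_{\tau,a}=\int k^{-1}\cdot w_\tau(k)\,d\kappa_{ia}(k).
\end{align}
The integrand is continuous, so $z_{\tau,a}$ is a well-defined element of $E$. Writing $D=D_i^j(y)$, we get from \eqref{basic} that
\begin{align}\label{bounds_w}
r(u_k)\leq 2D,\qquad\|w_\tau(k)-k\cdot y\|\leq 4D,\qquad\|k^{-1}\cdot w_\tau(k)-y\|\leq 8D,\quad\forall k\in G.
\end{align}
In particular, $\|z_{\tau,a}-y\|\leq 8D$.

\begin{lem}\label{Lem_centre}
In this situation, let
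\begin{align*}
\Delta=\eta\sqrt{2D}+4\sqrt{2D_a^j(y)},\qquad\gamma=\frac4\tau\left(\Delta^2+\Delta\sqrt{2D}\right).
\end{align*}
Then, for every $h\in K_i^{j+1}\cup K_a^{j+1}$,
\begin{align*}
\int\|w_\tau(kh)-w_\tau(k)\|\,d\kappa_{ia}(k)\leq\gamma,\qquad\|h\cdot z_{\tau,a}-z_{\tau,a}\|\leq 2\gamma+8\eta D.
\end{align*}
\end{lem}
\begin{proof}
Define $\xi:G\to L^2(\Omega\times\R)$ by $\xi(k)=p_{k\cdot y}-p_0$. Then $\|\xi(k)-\xi(k')\|^2=\|k\cdot y-k'\cdot y\|$. Thus $\xi$ is continuous, $[\xi]_{K_i^j}^2\leq 2D$, and $[\xi]_{K_a^j}^2\leq 2D_a^j(y)$. Moreover,
\begin{align*}
\left(\rho(\delta_h\ast\nu_i^j-\nu_i^j)\xi\right)(k)=p_{u_{kh}}-p_{u_k}.
\end{align*}
By (A3), the norm of this function in $L^2(\kappa_{ia};L^2(\Omega\times\R))$ is at most $\Delta$. The first inequality now follows from Lemma \ref{Lem_hilbert}, \eqref{bounds_w} and the Cauchy--Schwarz inequality.

For the second one, let $c(k)=k^{-1}\cdot w_\tau(k)$. Continuous affine maps commute with averages, so
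\begin{align*}
\Big\|h^{-1}\cdot z_{\tau,a}-\int c(kh)\,d\kappa_{ia}(k)\Big\|\leq\int\|(kh)^{-1}\cdot w_\tau(k)-(kh)^{-1}\cdot w_\tau(kh)\|\,d\kappa_{ia}(k)\leq 2\gamma.
\end{align*}
By (A1) and \eqref{bounds_w},
\begin{align*}
\Big\|\int c(kh)\,d\kappa_{ia}(k)-z_{\tau,a}\Big\|=\Big\|\int(c-y)\,d(\kappa_{ia}\ast\delta_h-\kappa_{ia})\Big\|\leq 8\eta D.
\end{align*}
This gives the desired bound for $h^{-1}$, which suffices because the sets are symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_crit}]
Since $L<2$, there is $N\geq 1$ such that $\Sigma=L^{-1}+\cdots+L^{-N}>1$. Choose $\beta\in(0,1)$ and then $n\geq 2$ such that
\begin{align*}
\theta=\Sigma^{-1}+80\beta<1,\qquad 800\,\theta^{n-2}\leq\tfrac14,
\end{align*}
and put $\tau_l=\beta^l/4$ for $0\leq l\leq N$. All these numbers depend only on $L$. We write $O(1)$ for a quantity bounded in terms of $L$, and $o(1)$ for a quantity bounded by a function of $L$ and $\eta$ that tends to $0$ with $\eta$. These bounds will not depend on the group, the triangle, the action or the point $x$.

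If $D^0(x)=0$, we take $x'=x$. Otherwise, after conjugating the action by a homothety, we may assume that $D^0(x)=1$. Then
\begin{align}\label{displ}
D^0(y)\leq 1+3\|y-x\|,\quad\forall y\in E.
\end{align}

For $j=2,\ldots,n$, we shall construct a point $y\in E$, an ordering $(i,a,b)$ of $\{1,2,3\}$, a continuous map $w:G\to E$ and a number $\varrho\leq 200\,\theta^{j-2}+o(1)$, all depending on $j$, such that
\begin{gather}
\|y-x\|=O(1),\qquad D_a^j(y)=o(1),\qquad D_b^j(y)=o(1),\label{ind1}\\
\int\|kg\cdot y-w(k)\|\,d\kappa_{ia}(k)\leq\varrho,\quad\forall g\in K_i^j.\label{ind2}
\end{gather}
For all $g,k\in G$, we have $\|g\cdot y-y\|\leq 2\|kg\cdot y-w(k)\|+2\|k\cdot y-w(k)\|$. Since $K_i^j$ contains the identity, \eqref{ind2} implies that
\begin{align}\label{ind3}
D_i^j(y)\leq 4\varrho.
\end{align}
Hence the point obtained for $j=n$ satisfies $D^n(y)\leq\frac14+o(1)$ and $\|y-x\|=O(1)$. This proves the proposition once $\eta$ is small enough.

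\medskip\noindent\emph{The case $j=2$.} Let $y_1=\int g\cdot x\,d\nu_2^0(g)$. Then $\|y_1-x\|\leq 1$, and $D_3^1(y_1)\leq 4$ by \eqref{displ}. Since $\|hg\cdot x-x\|\leq 3$ for $g,h\in K_2^0$, condition (A2) gives $D_2^1(y_1)\leq 3\eta$. Let $y$ be the point $z_{1/4,2}$ that \eqref{def_wz} associates to $y_1$ and $(K_3^1,\nu_3^1)$. Then $\|y-x\|\leq 33$, and Lemma \ref{Lem_centre} shows that $D_2^2(y)$ and $D_3^2(y)$ are $o(1)$. By \eqref{displ}, $D_1^2(y)\leq 100$. So \eqref{ind1} and \eqref{ind2} hold with $(i,a,b)=(1,2,3)$, $w(k)=k\cdot y$ and $\varrho=200$.

\medskip\noindent\emph{From $j$ to $j+1$.} Assume that \eqref{ind1} and \eqref{ind2} hold for some $j<n$, and let $u_k$, $w_\tau$ and $z_{\tau,\cdot}$ be associated to $y$ and $(K_i^j,\nu_i^j)$ as in \eqref{def_wz}. We alternate between the two remaining directions: put $a_l=a$ for even $l$, and $a_l=b$ for odd $l$. For $0\leq l\leq N$, let
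\begin{align*}
z_l=z_{\tau_l,a_l},\qquad S_l=\int s_{\tau_l}(u_k)\,d\kappa_{ia_l}(k).
\end{align*}
By \eqref{basic}, $s_{\tau_0}(u_k)\leq\E\|u_k-w(k)\|$. Hence $S_0\leq\varrho$ by \eqref{ind2}.

Let $k,k'\in G$ and $l<N$. The element $kk'^{-1}$ acts as an $L$-Lipschitz affine map sending $u_{k'}$ to $u_k$, and $r(u_{k'})\leq 8\varrho$ by \eqref{bounds_w} and \eqref{ind3}. Lemma \ref{Lem_compare} therefore gives
\begin{align*}
\|kk'^{-1}\cdot w_{\tau_l}(k')-w_{\tau_{l+1}}(k)\|+s_{\tau_{l+1}}(u_k)\leq L\,s_{\tau_l}(u_{k'})+80\beta\varrho.
\end{align*}
We integrate $k'$ against $\kappa_{ia_l}$ and $k$ against $\kappa_{ia_{l+1}}$. By convexity of the norm,
\begin{align}\label{step}
\int\|k\cdot z_l-w_{\tau_{l+1}}(k)\|\,d\kappa_{ia_{l+1}}(k)\leq LS_l-S_{l+1}+80\beta\varrho.
\end{align}
On the other hand,
\begin{align*}
\sum_{l=0}^{N-1}L^{-l-1}(LS_l-S_{l+1})=S_0-L^{-N}S_N\leq\varrho.
\end{align*}
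So there is $l<N$ with $LS_l-S_{l+1}\leq\varrho/\Sigma$. For this $l$, the left-hand side of \eqref{step} is at most $\theta\varrho$.

We claim that the point $y'=z_l$, the ordering $(a_{l+1},i,a_l)$ and the map $w'=w_{\tau_{l+1}}$ have the required properties at level $j+1$. First, $\|y'-y\|\leq 32\varrho=O(1)$. Next, by \eqref{ind1} and \eqref{ind3}, the number $\gamma$ in Lemma \ref{Lem_centre} is $o(1)$ for both directions $a_l$, $a_{l+1}$ and for each of $\tau_0,\ldots,\tau_N$. Applying that lemma to $\tau_l$ and $a_l$, we get
\begin{align*}
D_i^{j+1}(y')=o(1),\qquad D_{a_l}^{j+1}(y')=o(1).
\end{align*}
Finally, let $g\in K_{a_{l+1}}^{j+1}$ and $\kappa=\kappa_{ia_{l+1}}$. Then
\begin{align*}
\int\|kg\cdot y'-w'(k)\|\,d\kappa(k)\leq\int\|kg\cdot y'-w'(kg)\|\,d\kappa(k)+\int\|w'(kg)-w'(k)\|\,d\kappa(k).
\end{align*}
By \eqref{bounds_w}, the function $k\mapsto\|k\cdot y'-w'(k)\|$ is bounded on $G$ by $20D_i^j(y)=O(1)$. So the first integral on the right is at most $\theta\varrho+o(1)$, by (A1) and the choice of $l$. The second one is $o(1)$, by Lemma \ref{Lem_centre} applied to $\tau_{l+1}$ and $a_{l+1}$. Thus \eqref{ind2} holds at level $j+1$ with $\theta\varrho+o(1)$ in place of $\varrho$, and the construction is complete.
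\end{proof}

\section{{\bf Hyperbolic groups}}\label{S_hyp}

Let $H$ be a finite group generated by two subgroups $A$ and $B$. Let $P_A$, $P_B$ and $P_H$ be the operators $\rho(\sigma)$, where $\sigma$ is the uniform probability measure on $A$, $B$ and $H$ respectively. These are orthogonal projections on $\ell^2(H)$. As in \cite{DymJan,ErsJai}, we consider the number
\begin{align*}
\lambda(A,B)=\|P_AP_B-P_H\|=\|P_AP_BP_A-P_H\|^{1/2}.
\end{align*}
It is symmetric in $A$ and $B$, and it does not change if $\ell^2(H)$ is replaced by $\ell^2(H;\cH)$.

\begin{prop}\label{Prop_finite}
For every $1\leq L<2$, there is $\lambda>0$ with the following property. Let $G$ be a discrete group generated by subgroups $G_1,G_2,G_3$ such that, for all $i\neq a$, the group $\langle G_i,G_a\rangle$ is finite and $\lambda(G_i,G_a)\leq\lambda$. Then every $L$-Lipschitz affine action of $G$ on an $L^1$ space has a fixed point.
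\end{prop}
\begin{proof}
Let $n,\eta,C$ be given by Proposition \ref{Prop_crit}, and let $\lambda=\eta/4$. For all $j$, take $K_i^j=G_i$ with its uniform probability measure, and let $\kappa_{ia}$ be uniform on $H=\langle G_i,G_a\rangle$. Conditions (A1) and (A2) are clear. To check (A3), restrict $\xi$ to $H$, and let $d$ be the norm of $P_{G_i}\xi-P_H\xi$ in $L^2(\kappa_{ia};\cH)$. The identity
\begin{align*}
P_{G_i}\xi-P_H\xi=P_{G_i}(\xi-P_{G_a}\xi)+(P_{G_i}P_{G_a}-P_H)(\xi-P_H\xi)
\end{align*}
gives $d\leq[\xi]_{G_a}+\lambda([\xi]_{G_i}+d)$, and hence $d\leq 2[\xi]_{G_a}+2\lambda[\xi]_{G_i}$. Since $P_H\xi$ is constant on $H$, the left-hand side of (A3) is at most $2d$. So we have an $(n,\eta)$-triangle.

Here $D^n=D^0$. Starting from any point $x_0$, Proposition \ref{Prop_crit} produces a sequence with $D^0(x_m)\leq 2^{-m}D^0(x_0)$ and $\|x_{m+1}-x_m\|\leq 2^{-m}CD^0(x_0)$. Its limit is fixed by $G_1$, $G_2$ and $G_3$.
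\end{proof}

We apply this to triangles of groups of Kac--Moody--Steinberg type. Such groups were studied in \cite{ErsJai}, and hyperbolic examples were given in \cite{CCKW}. The coset graphs below are Wenger graphs \cite{Wen}. We include the short verification of the properties that we need.

Let $p$ be an odd prime, and let $V$ be the space of polynomials of degree at most $2$ in $\F_p[t]$. An element $c\in\F_p$ acts on $V$ by $f(t)\mapsto f(t+c)$. Let $U=V\rtimes\F_p$, let $A$ be the acting copy of $\F_p$, and let $B=\F_pt^2\subset V$. Any three of the vectors $f_c=(t+c)^2$, $c\in\F_p$, are linearly independent. In particular, $A$ and $B$ generate $U$. The \emph{coset graph} has vertex set $U/A\sqcup U/B$, and an edge joining $gA$ to $gB$ for each $g\in U$.

\begin{lem}\label{Lem_link}
The coset graph has girth at least $8$, and $\lambda(A,B)\leq\sqrt{2/p}$.
\end{lem}
\begin{proof}
Identifying $U/A$ with $V$, we see that the coset graph is the incidence graph between the points of $V$ and the lines $f+\F_pf_c$, where $f\in V$ and $c\in\F_p$. Two distinct lines share at most one point. Three of these lines cannot form a triangle, because their directions would be distinct and linearly dependent. This proves the first assertion.

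On $\ell^2(U/A)=\ell^2(V)$, the operator $P_AP_BP_A$ is the convolution with the law of $sf_c$, where $s$ and $c$ are independent and uniform in $\F_p$. Its eigenvalue at the character given by a nonzero linear form $\ell$ on $V$ is the proportion of $c\in\F_p$ with $\ell(f_c)=0$. Since $\ell(f_c)$ is a nonzero polynomial of degree at most $2$ in $c$, this proportion is at most $2/p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_hyp}]
Consider the triangle of groups with trivial face group, edge groups $G_1,G_2,G_3$ of order $p$, and three vertex groups isomorphic to $U$, in which $(G_i,G_{i+1})$ is identified with $(A,B)$ for each $i$ modulo $3$. Let $\Gamma_p$ be its direct limit. We give the triangle the hyperbolic metric with all angles equal to $\pi/4$. By Lemma \ref{Lem_link}, every cycle in the link of a vertex in the local development has length at least $2\pi$. By \cite[Theorem II.12.28]{BriHae}, the vertex groups embed in $\Gamma_p$, and $\Gamma_p$ acts properly and cocompactly on a $\operatorname{CAT}(-1)$ triangle complex. Hence $\Gamma_p$ is hyperbolic. Each edge of the complex lies in $p$ triangles, so geodesics can be extended indefinitely by \cite[Proposition II.5.10]{BriHae}. Therefore $\Gamma_p$ is infinite.

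Given $L<2$, choose $p$ so large that $\sqrt{2/p}$ is smaller than the constant $\lambda$ of Proposition \ref{Prop_finite}. Then every $L$-Lipschitz affine action of $\Gamma_p$ on an $L^1$ space has a fixed point. An infinite virtually cyclic group acts isometrically on $\R$ without fixed points, so $\Gamma_p$ is non-elementary.
\end{proof}

The passage to a common quotient below is the one used for uniformly curved Banach spaces in \cite[\S 2]{DruMac}.

\begin{proof}[Proof of Corollary \ref{Cor_acyl}]
For each $m\geq 1$, let $G_m$ be the group given by Theorem \ref{Thm_hyp} for $L=2-\frac1m$. By \cite[Theorem 1.1]{MinOsi}, every countable family of countable acylindrically hyperbolic groups has a common quotient that is finitely generated and acylindrically hyperbolic. Let $Q$ be such a quotient of the groups $G_m$. Fixed point properties pass to quotients, which gives (a). Part (b) is \cite[Theorem 1.2]{DruMac}.
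\end{proof}

\section{{\bf Higher rank groups}}\label{S_rank}

We now replace the finite groups by nilpotent ones. Let $H$ be a simply connected nilpotent Lie group whose Lie algebra is generated by two elements $X$ and $Y$. Assume that, for each $R>0$, there is an automorphism $\Theta_R$ of $H$ whose derivative multiplies both $X$ and $Y$ by $R$. Put
\begin{align*}
K_X(R)=\{\exp(tX)\ \mid\ |t|\leq R\},
\end{align*}
and let $\nu_X(R)$ be the image in $K_X(R)$ of the uniform probability measure on $[-R,R]$. Define $K_Y(R)$ and $\nu_Y(R)$ in the same way, and let $K(R)=K_X(R)\cup K_Y(R)$. The group $H$ is unimodular. We denote the Haar measure of a compact set $F$ by $|F|$ and, if $|F|>0$, the uniform probability measure on $F$ by $\kappa_F$.

\begin{lem}\label{Lem_nilp}
For every $\eta\in(0,1]$, there is $\varepsilon\in(0,1)$ with the following property. Let $R>0$, and let $F\subset H$ be a compact set of positive measure such that $|FK(R)^3|\leq 2|F|$. Then, for every $h\in K(\varepsilon R)$ and every continuous map $\xi:H\to\cH$,
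\begin{align*}
\|\rho(\delta_h\ast\nu_X(R)-\nu_X(R))\xi\|_{L^2(\kappa_F;\cH)}\leq\eta\,[\xi]_{K_X(R)}+4\,[\xi]_{K_Y(R)}.
\end{align*}
\end{lem}
\begin{proof}
Using $\Theta_R$, we may assume that $R=1$, and we drop it from the notation. Let $\nu=\nu_X\ast\nu_Y\ast\nu_Y\ast\nu_X$. The measure $\nu^{\ast m}$ is the image of the uniform measure on $[-1,1]^{4m}$ under an analytic map $\R^{4m}\to H$. The ranges of these maps cover $H$, because $\exp(\R X)$ and $\exp(\R Y)$ generate $H$. By Sard's theorem, one of the maps is a submersion at some point, and hence at almost every point by analyticity. We fix the corresponding $m$, so that $\nu^{\ast m}$ is absolutely continuous. For $h\in K$, put
\begin{align*}
\sigma_h=(\delta_h-\delta_e)\ast\nu_X\ast\nu_Y,\qquad\phi(h)=\|(\delta_h-\delta_e)\ast\nu^{\ast m}\|,\qquad\psi(h)=\|\sigma_h\ast\nu^{\ast m}\|.
\end{align*}
By the continuity of translations on $L^1(H)$, both $\phi(h)$ and $\psi(h)$ tend to $0$ as $h\to e$.

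We first bound the norm of $\rho(\sigma_h)$ on $L^2(H;\cH)$. Let $J=\rho(\delta_h-\delta_e)$ and $P=\rho(\nu)$. Since $\rho(\nu_X)$ and $\rho(\nu_Y)$ are self-adjoint, $P$ is positive semidefinite and $\rho(\sigma_h)\rho(\sigma_h)^*=JPJ^*$. For a unit vector $f$, H\"older's inequality for the spectral measure of $P$ gives
\begin{align*}
\langle PJ^*f,J^*f\rangle\leq\langle P^mJ^*f,J^*f\rangle^{1/m}\,\|J^*f\|^{2-2/m}\leq 4\|JP^m\|^{1/m}.
\end{align*}
Hence $\|\rho(\sigma_h)\|\leq 2\phi(h)^{1/(2m)}$.

We may assume that $M=[\xi]_{K_X}+[\xi]_{K_Y}$ is finite. Setting $\zeta=\xi-\rho(\nu^{\ast m})\xi$, we have
\begin{align*}
\rho(\delta_h\ast\nu_X-\nu_X)\xi=\rho(\delta_h\ast\nu_X-\nu_X)(\xi-\rho(\nu_Y)\xi)+\rho(\sigma_h\ast\nu^{\ast m})\xi+\rho(\sigma_h)\zeta.
\end{align*}
The first term is bounded pointwise by $2[\xi]_{K_Y}$. The second is bounded pointwise by $(4m+3)M\psi(h)$, because $\sigma_h\ast\nu^{\ast m}$ has total mass zero and is supported in $K^{4m+3}$. As for the third, $\zeta$ is bounded pointwise by $4mM$, and the values of $\rho(\sigma_h)\zeta$ on $F$ do not change if $\zeta$ is multiplied by the indicator function of $FK^3$. Therefore
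\begin{align*}
\|\rho(\sigma_h)\zeta\|_{L^2(\kappa_F;\cH)}\leq 2\phi(h)^{1/(2m)}\cdot 4mM\left(\frac{|FK^3|}{|F|}\right)^{1/2}\leq 12\,mM\phi(h)^{1/(2m)}.
\end{align*}
It remains to choose $\varepsilon$ so that $(4m+3)\psi(h)+12m\phi(h)^{1/(2m)}\leq\eta$ for all $h\in K(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_rank}]
By Lemma \ref{Lem_induc}, it is enough to consider a continuous $L$-Lipschitz affine action of $G$ on a separable $L^1$ space $E$. Let $n,\eta,C$ be given by Proposition \ref{Prop_crit}.

\medskip\noindent\emph{Three one-parameter subgroups.} Let $\mathfrak g$ be the Lie algebra of $G$. Each simple factor of $\mathfrak g$ contains a subalgebra isomorphic to $\mathfrak{sl}_3(\R)$ or $\mathfrak{sp}_4(\R)$; see \cite[Proposition I.1.6.2]{Mar}. In each of these subalgebras, choose root vectors for the two simple roots and for the lowest root. These three vectors generate the subalgebra, and the three roots are pairwise linearly independent. Summing over the factors, we obtain three nilpotent elements $X_1,X_2,X_3$ of $\mathfrak g$.

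For $i\neq a$, the independence of the roots provides $Z\in\mathfrak g$ with $[Z,X_i]=X_i$ and $[Z,X_a]=X_a$. So the Lie algebra generated by $X_i$ and $X_a$ is graded by the positive integers, and in particular it is nilpotent. Let $H_{ia}$ be the corresponding simply connected group, which comes with a homomorphism to $G$. It satisfies the assumptions of Lemma \ref{Lem_nilp}, with $\Theta_R$ induced by $\exp(\log R\cdot\ad Z)$. Choose $\varepsilon\leq\eta$ for which that lemma holds for all six ordered pairs $(X_i,X_a)$.

\medskip\noindent\emph{A triangle at every scale.} Fix $R>0$. Let $K_i^j$ and $\nu_i^j$ be the images in $G$ of $K_{X_i}(\varepsilon^jR)$ and $\nu_{X_i}(\varepsilon^jR)$. Then (A2) holds because $\varepsilon\leq\eta$. Let $B$ be a compact neighbourhood of the identity in $H_{ia}$, and let $F=\Theta_S(B)$. Since $\Theta_{1/S}$ contracts compact sets to the identity as $S\to\infty$, for large $S$ we have
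\begin{align*}
\frac{|FK(R)^3|}{|F|}=\frac{|B\,\Theta_{1/S}(K(R)^3)|}{|B|}\leq 1+\frac\eta2.
\end{align*}
Let $\kappa_{ia}$ be the image of $\kappa_F$ in $G$. The last inequality gives (A1), and Lemma \ref{Lem_nilp} gives (A3). We have thus constructed an $(n,\eta)$-triangle. Put $q=\varepsilon^n$ and
\begin{align*}
d_R(x)=\sup\left\{\|\exp(tX_i)\cdot x-x\|\ \mid\ |t|\leq R,\ i\in\{1,2,3\}\right\}.
\end{align*}
By Proposition \ref{Prop_crit}, for all $R>0$ and $x\in E$, there is $x'\in E$ such that
\begin{align}\label{halve}
d_{qR}(x')\leq\tfrac12d_R(x),\qquad\|x'-x\|\leq C\,d_R(x).
\end{align}

\medskip\noindent\emph{A point fixed by the three subgroups.} Let $\mathfrak g'$ be the Lie algebra generated by $X_1,X_2,X_3$. The subgroups $\exp(\R X_i)$ generate the connected Lie subgroup $G'$ of $G$ with Lie algebra $\mathfrak g'$. The projection of $\mathfrak g'$ to each simple factor of $\mathfrak g$ is simple, so the radical of $\mathfrak g'$ vanishes. By the Jacobson--Morozov theorem, each $X_i$ belongs to an $\mathfrak{sl}_2$-triple in $\mathfrak g'$. Hence there is $Z_i\in\mathfrak g'$ such that $[Z_i,X_i]=X_i$ and $\ad Z_i$ is diagonalisable over $\R$ on $\mathfrak g$.

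The element $g_i=\exp(-\log q\cdot Z_i)\in G'$ conjugates $\exp(tX_i)$ to $\exp(q^{-1}tX_i)$. Choose $c$ such that each $g_i$ is a product of at most $c$ elements of the form $\exp(tX_a)$ with $|t|\leq 1$. By \eqref{word},
\begin{align*}
d_{q^{-m}}(x)\leq L(2cm+1)\,d_1(x),\quad\forall m\geq 1,\ \forall x\in E.
\end{align*}
Fix $m$ with $2^{-m}L(2cm+1)\leq\frac12$. Given $x\in E$, we apply \eqref{halve} successively with $R=q^{-m},\ldots,q^{-1}$, and obtain $x''\in E$ such that
\begin{align*}
d_1(x'')\leq\tfrac12d_1(x),\qquad\|x''-x\|\leq 2CL(2cm+1)\,d_1(x).
\end{align*}
Iterating this procedure yields a Cauchy sequence, whose limit $x_\infty$ is fixed by $G'$.

\medskip\noindent\emph{A point fixed by $G$.} We finish with Mautner's argument. Let $Y\in\mathfrak g$ be an eigenvector of $\ad Z_1$ with eigenvalue $\lambda\neq 0$. Since $\exp(sZ_1)$ fixes $x_\infty$,
\begin{align*}
\|\exp(Y)\cdot x_\infty-x_\infty\|\leq L\,\|\exp(e^{-s\lambda}Y)\cdot x_\infty-x_\infty\|,\quad\forall s\in\R.
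\end{align*}
Letting $s\lambda\to\infty$, we see that $\exp(Y)$ fixes $x_\infty$. The subalgebra generated by all such $Y$ is normalised by every eigenspace of $\ad Z_1$, so it is an ideal of $\mathfrak g$. It contains $X_1$, which has a nonzero component in each simple factor. Hence this ideal is $\mathfrak g$, and $x_\infty$ is fixed by $G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaFuGeMo}
U.~Bader, A.~Furman, T.~Gelander, and N.~Monod.
Property (T) and rigidity for actions on Banach spaces.
\emph{Acta Math.}, 198:57--105, 2007.

\bibitem{BaGeMo}
U.~Bader, T.~Gelander, and N.~Monod.
A fixed point theorem for $L^1$ spaces.
\emph{Invent. Math.}, 189:143--148, 2012.

\bibitem{BriHae}
M.~R. Bridson and A.~Haefliger.
\emph{Metric spaces of non-positive curvature}.
Springer, 1999.

\bibitem{CCKW}
P.-E. Caprace, M.~Conder, M.~Kaluba, and S.~Witzel.
Hyperbolic generalized triangle groups, property (T) and finite simple quotients.
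\emph{J. Lond. Math. Soc. (2)}, 106:3577--3637, 2022.

\bibitem{ChaKre}
R.~V. Chacon and U.~Krengel.
Linear modulus of a linear operator.
\emph{Proc. Amer. Math. Soc.}, 15:553--559, 1964.

\bibitem{DruMac}
C.~Dru\c{t}u and J.~M. Mackay.
Actions of acylindrically hyperbolic groups on $\ell^1$.
arXiv:2309.12915.

\bibitem{DymJan}
J.~Dymara and T.~Januszkiewicz.
Cohomology of buildings and their automorphism groups.
\emph{Invent. Math.}, 150:579--627, 2002.

\bibitem{ErsJai}
M.~Ershov and A.~Jaikin-Zapirain.
Property (T) for noncommutative universal lattices.
\emph{Invent. Math.}, 179:303--347, 2010.

\bibitem{Gar}
C.~Gartland.
Hyperbolic metric spaces and stochastic embeddings.
arXiv:2406.10986.

\bibitem{GaVeZh}
C.~Gartland, I.~Vergara, and T.~Zheng.
$L_1$ actions and embeddings of Property A spaces.
arXiv:2606.17346.

\bibitem{KadPel}
M.~I. Kadec and A.~Pe{\l}czy\'nski.
Bases, lacunary sequences and complemented subspaces in the spaces $L_p$.
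\emph{Studia Math.}, 21:161--176, 1962.

\bibitem{LaaSal}
T.~de~Laat and M.~de~la Salle.
Actions of higher rank groups on uniformly convex Banach spaces.
arXiv:2303.01405.

\bibitem{Mar}
G.~A. Margulis.
\emph{Discrete subgroups of semisimple Lie groups}.
Springer, 1991.

\bibitem{MinOsi}
A.~Minasyan and D.~Osin.
Acylindrically hyperbolic groups with exotic properties.
\emph{J. Algebra}, 522:218--235, 2019.

\bibitem{Opp2}
I.~Oppenheim.
Averaged projections, angles between groups and strengthening of Banach property (T).
\emph{Math. Ann.}, 367:623--666, 2017.

\bibitem{Opp}
I.~Oppenheim.
Banach property (T) for $\operatorname{SL}_n(\Z)$ and its applications.
\emph{Invent. Math.}, 234:893--930, 2023.

\bibitem{Sha}
Y.~Shalom.
Rigidity of commensurators and irreducible lattices.
\emph{Invent. Math.}, 141:1--54, 2000.

\bibitem{Wen}
R.~Wenger.
Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s.
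\emph{J. Combin. Theory Ser. B}, 52:113--116, 1991.

\end{thebibliography}

\end{document}
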